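\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}

\title{Thresholds for Detecting an Anomalous Surface in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-dimensional lattice surface, of unknown position and arbitrary shape, may cross a box of side $n$ in $\Z^d$. Each node carries an independent Gaussian observation of unit variance, whose mean is $\mu_n$ on the surface and zero elsewhere. We determine the minimax detection threshold up to constant factors for all $1\le k<d$. It is $n^{d/2-k}$ if $d<2k$ and of order one if $d>2k$. In the critical dimension $d=2k$ there are three regimes: the threshold is $(\log n)^{-1/2}$ for $k=1$, it is $(\log n\log\log n)^{-1/2}$ for $k=2$, and it is $(\log n)^{-k/4}$ for $k\ge3$. The first case shows that the bound of Chatterjee and Zeitouni is optimal for undirected planar crossings. The lower bounds come from a random surface whose intersection with an independent copy has exponential moments of the largest possible order. In particular, surfaces with exponential intersection tails exist if and only if $d>2k$, which extends a theorem of Benjamini, Pemantle and Peres on paths.
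\end{abstract}

\noindent{\small\emph{AMS subject classifications.} Primary 62C20, 62G10; secondary 60D05, 28A75.\\
\emph{Keywords.} Minimax detection, random surfaces, exponential intersection tails, multi-scale analysis.}

\section{Introduction}

\subsection{General problem}
How faint can a thin set be and still be detected in a noisy network, if only its topology is known? Arias-Castro, Cand\`es, Helgason and Zeitouni \cite{ACHZ} studied this question for a directed path of length $n$ with known starting point, along which standard Gaussian observations are shifted by $\mu_n$. In dimension $d\ge3$ a small constant shift cannot be reliably detected. In the plane, detection is possible if $\mu_n\gg(\log n)^{-1/2}$ and impossible if $\mu_n\ll(\log n)^{-1}(\log\log n)^{-1/2}$. Chatterjee and Zeitouni \cite{CZ} removed the assumption that the starting point is known, and observed that their test also applies to undirected paths crossing a box. The distance between the two bounds stayed the same.

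The question is equally natural for interfaces and sheets. Arias-Castro, Cand\`es and Durand \cite{ACD} analyzed scan statistics for tubes around $C^2$ submanifolds, and obtained lower bounds within logarithmic factors for bands around curves and paths; see also \cite{ADH} for point clouds. Here we treat crossing surfaces of every dimension and codimension, with no assumption on smoothness or area, and prove bounds that match up to constants. Most of the work concerns the case $d=2k$, in which two surfaces in general position meet in isolated points. Paths in the plane are the first instance of this case, but their threshold does not persist in the higher ones.

Our tests have a geometric part and a statistical part. The geometric part shows that any crossing surface of moderate area, viewed at a suitable resolution, contains a large piece of a Lipschitz graph, and that the coarser this resolution has to be, the stronger the signal on the piece. Deep results of the same kind are due to David and Semmes \cite{DS} and Young \cite{Y}. We give an elementary proof of what we need. It uses a lattice form of the Federer--Fleming deformation \cite{FF} and the fact that the slices of a cycle have bounded variation \cite{JS,AK,DHMS}. The statistical part starts from the principle, due to Dorronsoro \cite{Do}, that a Lipschitz function is nearly affine at most scales. For $k\ge3$ a scan at one such scale is optimal. For $k\le2$ we iterate quadratic forms. This idea is taken from \cite{CZ}, where it was inspired by work on directed polymers \cite{La}. Our forms depend on a guessed tangent plane, and we evaluate them at complex arguments, so that Jensen's formula can replace normal approximation.

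The lower bounds in \cite{ACHZ} use the unpredictable paths of Benjamini, Pemantle and Peres \cite{BPP} and H\"aggstr\"om and Mossel \cite{HM}. The prior used there changes the slope by $1/\log n$ at each scale, so that the changes are summable. We bend a plane by $1/\sqrt{\log n}$ at each scale, using random local rigid motions. The result need not be a graph, but its area stays bounded because the \emph{squares} of the angles are summable, as in Toro's parametrization theorem \cite{To}. The tangent plane then performs a random walk across scales. The three critical regimes reflect the growth of the Green function of a random walk in dimensions one, two, and three or more.

\subsection{Mathematical formulation of the detection problem}
Fix integers $1\le k<d$, and put $m=d-k$ and $V_n=\{0,\dots,n\}^d$. A \emph{$k$-cell} is a unit cube $x+[0,1]^I$, where $x\in\Z^d$ and $I$ is a set of $k$ coordinate directions. It is \emph{horizontal} if $I=\{1,\dots,k\}$. For a set $\Gamma$ of $k$-cells, the boundary $\partial\Gamma$ consists of the $(k-1)$-cells that lie in an odd number of cells of $\Gamma$. A set $\Gamma$ of $k$-cells in $[0,n]^d$ is a \emph{crossing surface} if
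\begin{itemize}
\item[(i)] every cell of $\partial\Gamma$ lies in the side wall $\partial([0,n]^k)\times[0,n]^m$, and
\item[(ii)] an odd number of horizontal cells of $\Gamma$ lie above each unit cube of $[0,n]^k$.
\end{itemize}
Thus crossing surfaces are the nontrivial mod $2$ cycles relative to the wall. For $k=1$ they include all self-avoiding paths from the left face to the right face. For $k=d-1$ they are interfaces separating the top from the bottom. Overhangs, handles and extra components are allowed. We write $V(\Gamma)$ for the set of corners of the cells of $\Gamma$.

We observe independent Gaussian variables $(X_v)_{v\in V_n}$ of unit variance.
\begin{itemize}
\item Under the \textbf{null hypothesis}, with law $\pr_0$, all means are zero.
\item Under the \textbf{alternative} there is a crossing surface $\Gamma$ such that the mean is $\mu_n>0$ on $V(\Gamma)$ and zero elsewhere. We denote this law by $\pr_\Gamma$.
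\end{itemize}
The risk of a test $T_n$ with values in $\{0,1\}$ is
\[
\gamma(T_n)=\pr_0(T_n=1)+\max_\Gamma\pr_\Gamma(T_n=0).
\]
A sequence of tests is \emph{asymptotically powerful} if $\gamma(T_n)\to0$, and \emph{asymptotically powerless} if $\liminf\gamma(T_n)\ge1$. We allow auxiliary randomness. It can be removed by taking the more likely decision given the data, which at most doubles the risk.

\subsection{Main results}
Define
\[
\mu_n^*=\begin{cases}
n^{d/2-k}&\text{if }d<2k,\\
(\log n)^{-1/2}&\text{if }d=2k=2,\\
(\log n\,\log\log n)^{-1/2}&\text{if }d=2k=4,\\
(\log n)^{-k/4}&\text{if }d=2k\ge6,\\
1&\text{if }d>2k.
\end{cases}
\]

\begin{thm}\label{main}
Let $d\ge2k$. There are constants $0<c<C<\infty$, depending only on $d$, such that asymptotically powerful tests exist if $\mu_n\ge C\mu_n^*$, and all tests are asymptotically powerless if $\mu_n\le c\mu_n^*$.

For $d<2k$, the same two conclusions hold if $\mu_n/\mu_n^*\to\infty$ and if $\mu_n/\mu_n^*\to0$, respectively.
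\end{thm}

The lower bound rests on the following construction.

\begin{thm}\label{EIT}
There are constants $c,C>0$ such that for all large $n$ there is a law on crossing surfaces for which two independent samples satisfy
\[
\E\exp\big(\lambda\,|V(\Gamma)\cap V(\Gamma')|\big)\le1+C\lambda n^{2k-d}\qquad\text{for }0\le\lambda\le c(\mu_n^*)^2 .
\]
\end{thm}

\begin{rem}
The range of $\lambda$ is optimal up to a constant. For any law on crossing surfaces, the left side is the second moment of the likelihood ratio at $\mu_n=\sqrt\lambda$. If it stays bounded, the Cauchy--Schwarz inequality rules out asymptotically powerful tests, and so $\lambda=O((\mu_n^*)^2)$. Hence crossing surfaces with exponential intersection tails, uniformly in $n$, exist exactly when $d>2k$. For $k=1$, existence when $d\ge3$ is due to \cite{BPP}.
\end{rem}

\begin{rem}
For $k=1$ the lower bound remains valid if the alternative is restricted to self-avoiding crossing paths, since every crossing contains one and passing to subsets reduces intersections. In the plane our random path is not directed. So we close the gap of \cite{CZ} for undirected crossings, but we do not improve its lower bound for the smaller class of directed paths.
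\end{rem}

\begin{rem}
The three critical cases have a common form. Put
\begin{equation}\label{Lambda}
\Lambda(\ell)=\sum_{1\le j\le\ell}(\ell/j)^{k/2}.
\end{equation}
Then $(\mu_n^*)^{-2}\asymp\Lambda(\log n)$ whenever $d=2k$. In both halves of the proof, $\sqrt{j/\ell}$ is the angle through which the tangent plane turns during $j$ out of $\ell$ scales.
\end{rem}

\subsection{Notation}
We write $[N]=\{0,\dots,N-1\}$, $\av$ for an average, and $B(z,r)$ for a closed Euclidean ball. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $d$ unless we say otherwise, and $a\asymp b$ means $ca\le b\le Ca$. Throughout, $n$ is large.

\section{Proof of Theorems \ref{main} and \ref{EIT}}

\subsection{Upper bound for the detection threshold}
Adding independent noise and rescaling lowers the mean, so we may decrease $\mu_n$ when convenient.

\subsubsection{The noncritical dimensions}
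If $d<2k$, use $\sum_vX_v$. Its standard deviation is $(n+1)^{d/2}$, and under any alternative its mean is at least $\mu_nn^k$.

Let $d>2k$. Each connected component of $\Gamma$ satisfies (i), which forces its parity in (ii) to be the same above adjacent unit cubes. So some component projects onto $[0,n]^k$, and $V(\Gamma)$ contains a self-avoiding path with $n$ nodes. Reject if the sum along some self-avoiding path with $n$ nodes exceeds $\mu_nn/2$. The risk is at most $2(n+1)^d(2d)^ne^{-\mu_n^2n/8}$, which tends to zero if $\mu_n$ is a large constant.

\subsubsection{Pieces of Lipschitz graphs}
Now let $d=2k$. A \emph{$K$-piece of size $N$} is a set
\[
S=\{(x,f(x)):x\in E\}\subset[N]^k\times[N]^k,
\]
where $|E|\ge N^k/K$ and $f$ is $K$-Lipschitz on $E$. A \emph{copy} of $S$ is obtained by permuting coordinates and translating. The following two propositions are proved in \S\ref{s:test} and \S\ref{s:structure}.

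\begin{prop}\label{test}
For each $K\ge1$ there is $C_K$ such that the following holds for all large $\ell$, with $N=2^\ell$. There is a test, based on independent Gaussian variables $(Y_v)_{v\in[N]^d}$ of unit variance, such that:
\begin{itemize}
\item[(a)] if all means vanish, it rejects with probability at most $e^{-\ell^2}$;
\item[(b)] if all means lie in $[0,e^{\ell^2}]$ and are at least $\nu=C_K\Lambda(\ell)^{-1/2}$ on some $K$-piece of size $N$, it accepts with probability at most $e^{-\ell^2}$.
\end{itemize}
\end{prop}

\begin{prop}\label{structure}
There is $K=K(d)$ with the following property. Let $N_0,\dots,N_{i_*-1}$ be integers, each at least $K4^{i_*}$. Put $R_0=1$ and $R_{i+1}=R_iN_i$, and suppose that $R_{i_*}\le\sqrt n$. Then for every crossing surface $\Gamma$, either
\begin{itemize}
\item[(a)] $|V(\Gamma)|\ge2^{i_*}n^k/K$, or
\item[(b)] for some $i<i_*$, the set $\big\{v\in\Z^d:|V(\Gamma)\cap(R_iv+[R_i]^d)|\ge2^iR_i^k/K\big\}$ contains a copy of a $K$-piece of size $N_i$.
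\end{itemize}
\end{prop}

\subsubsection{Proof of the upper bound in the critical dimension}
Let $L=\log n$ and $\mu_n=C_*\mu_n^*$, with $C_*$ a large constant. Take $K$ from Proposition \ref{structure} and set
\[
i_*=\lceil k\log_2L\rceil,\qquad \ell_i=\Big\lfloor\frac{\log_2n}{4(i+1)^2}\Big\rfloor,\qquad N_i=2^{\ell_i}\quad(0\le i<i_*).
\]
Then $\ell_i\ge cL/(\log L)^2$ and $\sum_i\ell_i\le\frac12\log_2n$, so that proposition applies. Attach artificial independent standard Gaussians to the nodes outside $V_n$, and put
\[
Y^{(i)}_v=R_i^{-k}\sum_{x\in R_iv+[R_i]^d}X_x .
\]
For each $i$ these variables are independent, and they have unit variance because $d=2k$.

Apply the test of Proposition \ref{test} to $Y^{(i)}$ for every $i<i_*$, every window $v_0+[N_i]^d$ that contains a block meeting $V_n$, and every permutation of the coordinates. Reject if one of these tests rejects, or if $\sum_{v\in V_n}X_v>L^{1/4}n^k$. The type I error is at most $o(1)+Cn^d\sum_ie^{-\ell_i^2}=o(1)$.

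Fix $\Gamma$. In case (a) of Proposition \ref{structure} the total sum has mean at least $cL^{k/2}n^k$, so we reject with probability $1-o(1)$. In case (b), the means of $Y^{(i)}$ lie in $[0,n^d]\subset[0,e^{\ell_i^2}]$ and are at least $2^i\mu_n/K$ on a copy of a $K$-piece. Since $\Lambda(\ell_i)\ge c(i+1)^{-2k}\Lambda(L)$,
\[
(2^i\mu_n/K)^2\Lambda(\ell_i)\ge c\,4^i(i+1)^{-2k}C_*^2\ge C_K^2
\]
for all $i$, if $C_*$ is large. The corresponding test rejects with probability at least $1-e^{-\ell_i^2}$. Both bounds are uniform in $\Gamma$. \qed

\subsection{Lower bound for the detection threshold}
In this subsection $1\le k<d$ are arbitrary.

\subsubsection{A randomly bent plane}
Let $\omega_d$ be the volume of the unit ball, and put $p_0=4^{-d}\omega_d\exp(-4^d\omega_d)$ and $\eps=p_0/(32d)$. For a sufficiently small constant $b=b(d)>0$ define
\[
\beta(r)=\begin{cases}b\,(r/n)^{1/(2d)}&\text{if }d<2k,\\ b\,(\log n)^{-1/2}&\text{if }d=2k,\\ b\,r^{-1/(2d)}&\text{if }d>2k,\end{cases}
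\qquad h(r)=r\beta(r).
\]
Put $r_j=ne^{-\eps j}$, $\beta_j=\beta(r_j)$ and $h_j=h(r_j)$, and let $j_*$ be the last index with $h_j\ge1$. For $0\le j\le j_*$,
\begin{equation}\label{param}
\beta_j\le b,\qquad \sum_{i\le j_*}\beta_i^2\le Cb^2,\qquad e^{-2\eps}\le\frac{h_{j+1}}{h_j}\le e^{-\eps/2},\qquad \frac{\beta_{j+1}}{r_{j+1}}\ge e^{\eps/2}\frac{\beta_j}{r_j}.
\end{equation}

A \emph{$\beta$-rotation} is a rotation of $\R^d$ in a uniformly random two-dimensional subspace, through an independent angle uniform in $[-\beta,\beta]$. Independently for each step $j=1,\dots,j_*$, take a Poisson process in $\R^d$ of intensity $r_j^{-d}$. Mark each of its points $u$ with a $\beta_j$-rotation $O_u$ and a vector $t_u$ uniform in $B(0,h_j)$, all independent. Call $u$ a \emph{center} if no other point of the process lies within distance $4r_j$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and define
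\[
\phi_j(x)=x+\sum_{\text{centers }u}\chi\big(|x-u|/r_j\big)\big[(O_u-\mathrm{Id})(x-u)+t_u\big].
\]
The summands have disjoint supports, so
\begin{equation}\label{phi}
|\phi_j(x)-x|\le Ch_j,\qquad\|D\phi_j-\mathrm{Id}\|\le C\beta_j,\qquad\|D^2\phi_j\|\le C\beta_j/r_j .
\end{equation}
For small $b$, $\phi_j$ is a diffeomorphism of $\R^d$ whose inverse obeys bounds of the same form. The law of $\phi_j$ is invariant under conjugation by rigid motions. Let $U$ be independent and uniform in $[n/3,2n/3]^m$, and put
\[
\Sigma_0=\R^k\times\{U\},\qquad\Sigma_j=\phi_j^{-1}(\Sigma_{j-1}),\qquad\cN=\{z\in V_n:\dist(z,\Sigma_{j_*})\le\sqrt d\}.
\]
The next lemma is deterministic. Its proof is in \S\ref{s:geom}.

\begin{lem}\label{geom}
Let $\Sigma_0$ be any $k$-plane, let $\phi_j$ be any smooth maps satisfying \eqref{phi}, and let $\Sigma_j=\phi_j^{-1}(\Sigma_{j-1})$. For small $b$ the following hold, with constants independent of $b$.
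\begin{itemize}
\item[(a)] If $j\le j'$, every point of $\Sigma_{j'}$ is within distance $Ch_j$ of $\Sigma_j$.
\item[(b)] If $x,y\in\Sigma_j$, then $\dist(y-x,T_x\Sigma_j)\le C\beta_j|y-x|^2/r_j$, where $T_x\Sigma_j$ is the tangent space.
\item[(c)] If $0<\rho\le r$, every set $\Sigma_j\cap B(z,r)$ can be covered by $C(r/\rho)^k$ balls of radius $\rho$.
\item[(d)] If $\Sigma_0=\R^k\times\{U\}$ as above, then $\cN\supset V(\Gamma)$ for some crossing surface $\Gamma$.
\end{itemize}
\end{lem}

\subsubsection{Hitting one or two points}
Let $\cF_j$ be generated by $U$ and the marked processes of steps $1,\dots,j$. Define the events
\[
H(z,j)=\{\dist(z,\Sigma_j)\le C_0h_j\}.
\]
By Lemma \ref{geom}(a) we can fix $C_0$, independently of $b$, so that $z\in\cN$ implies $H(z,j)$ for all $0\le j\le j_*$. We take $b$ so small that $C_0h_j\le r_j/8$ and
\begin{equation}\label{local}
\phi_{i+1}\circ\dots\circ\phi_{j'}\big(B(z,r_{j'}/4)\big)\subset B(z,r_i/2)\qquad(i\le j').
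\end{equation}
The restriction of $\phi_i$ to $B(z,r_i/2)$ depends only on the marked points in $B(z,7r_i)$. We therefore have the following locality property.
\begin{itemize}
\item[(L)] If $j\le j'$ and $|z'-z|\le r_{j'}/8$, then $H(z',j')$ is determined by $\cF_j$ and the marked points of the steps $i\in(j,j']$ that lie in $B(z,7r_i)$.
\end{itemize}
The following estimates are proved in \S\ref{s:hit}. From here on $b$ is fixed.

\begin{prop}\label{hit}
Let $0\le j\le j'\le j_*$ and $z\in\R^d$. Then
\begin{equation}\label{one}
\pr\big(H(z,j')\mid\cF_j\big)\le C(h_{j'}/h_j)^m .
\end{equation}
If $d=2k$ and $r_{j'}/10\le|z'-z|\le r_{j'}/8$, then
\begin{equation}\label{two}
\pr\big(H(z,j')\cap H(z',j')\mid\cF_j\big)\le C(h_{j'}/h_j)^m(1+j'-j)^{-m/2}.
\end{equation}
\end{prop}

\subsubsection{Proof of Theorem \ref{EIT}}
We first bound $\pr(Z\subset\cN)$ for a set $Z\subset V_n$ of $p\ge1$ points. As in arguments by local nondeterminism \cite{Pi}, each point is given some randomness that does not affect the earlier ones.

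Choose $z_1\in Z$, and successively let $z_i$ be a point of $Z$ farthest from $\{z_1,\dots,z_{i-1}\}$. Let $\rho_i$ be this distance, with $\rho_1=\sqrt d\,n$. Then $\rho_1\ge\rho_2\ge\dots\ge1$. For $l\ge2$, the \emph{parent} of $l$ is the first $i<l$ with $|z_l-z_i|=\rho_l$. Ordering siblings by their indices gives an ordered rooted tree. Let $l^-$ be the sibling immediately before $l$, or the parent of $l$ if there is none. For $\rho\le\rho'$ put
\[
w(\rho,\rho')=\begin{cases}1&\text{if }\rho<r_{j_*},\\ h(\rho)^{-m}&\text{if }\rho\ge r_{j_*}\text{ and }d\ne2k,\\ h(\rho)^{-m}\big(1+\log(\rho'/\rho)\big)^{-m/2}&\text{if }\rho\ge r_{j_*}\text{ and }d=2k.\end{cases}
\]
We claim that
\begin{equation}\label{ppoint}
\pr(Z\subset\cN)\le C^pn^{-m}\prod_{l=2}^pw(\rho_l,\rho_{l^-}).
\end{equation}

Put $s_1=0$. For $i\ge2$, let $s_i$ be the minimum of $j_*$ and the first $j$ with $r_j\le\rho_i/20$. For $l\ge2$, let $a_l$ be the largest $j\in\Z$ with $ne^{-\eps j}\ge8\rho_l$. Call a child $l$ of $i$ \emph{used} if $d=2k$, $\rho_l\ge r_{j_*}$ and $a_l\ge s_i$. Define
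\[
A_i=H(z_i,j_*)\cap\bigcap_{l\text{ a used child of }i}\big(H(z_i,a_l)\cap H(z_l,a_l)\big).
\]
If $Z\subset\cN$, then $H(z_1,0)$ and all the $A_i$ occur.

By (L), $A_i$ is determined by $\cF_{s_i}$ and the marked points of the steps $j>s_i$ in $B(z_i,7r_j)$. For $i'<i$ we have $s_{i'}\le s_i$, and $|z_i-z_{i'}|\ge\rho_i\ge20r_j$ whenever $s_i<j\le j_*$. Hence, given $\cF_{s_i}$, the event $A_i$ is independent of $(A_1,\dots,A_{i-1})$. It follows that
\begin{equation}\label{product}
\pr(Z\subset\cN)\le\pr(H(z_1,0))\prod_{i=1}^p\big\|\pr(A_i\mid\cF_{s_i})\big\|_\infty .
\end{equation}

The times $a_l$ of the used children of $i$ form a nondecreasing sequence between $s_i$ and $j_*$. Let $\Delta_l$ be the difference between $a_l$ and the preceding time in this sequence, or $a_l-s_i$ for the first one. Apply \eqref{two} on each of these time intervals and \eqref{one} on the last interval, which ends at $j_*$. The ratios of the $h_j$ telescope, and we get
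\[
\pr(A_i\mid\cF_{s_i})\le C(h_{j_*}/h_{s_i})^m\prod_{l\text{ a used child of }i}C(1+\Delta_l)^{-m/2}.
\]
For every child $l$ of $i$ we have $\rho_i\ge\rho_{l^-}$, and
\[
a_l=\eps^{-1}\log(n/\rho_l)+O(1),\qquad s_i\le\eps^{-1}\log(n/\rho_i)+O(1).
\]
So $1+\Delta_l\ge c(1+\log(\rho_{l^-}/\rho_l))$ for a used child, while $\log(\rho_{l^-}/\rho_l)\le C$ for a child with $a_l<s_i$. Moreover $h_{j_*}\le C$, and $(h_{j_*}/h_{s_i})^m\le C\min\{1,h(\rho_i)^{-m}\}$ for $i\ge2$. Finally $\pr(H(z_1,0))\le C(h_0/n)^m$. Inserting these bounds in \eqref{product} proves \eqref{ppoint}.

Let $\cN'$ be an independent copy of $\cN$, and condition on it. By Lemma \ref{geom}(c), $|\cN'\cap B(z,r)|\le Cr^k$ for $r\ge1$. This implies, uniformly in $z$ and $1\le\rho'\le\sqrt d\,n$,
\begin{equation}\label{green}
\sum_{z'\in\cN':\,1\le|z'-z|\le\rho'}w(|z'-z|,\rho')\le C(\mu_n^*)^{-2}.
\end{equation}
To see this, split the sum into dyadic shells. If $d=2k$, it is at most
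\[
Cr_{j_*}^k+C(\log n)^{k/2}\sum_{0\le s\le C\log n}(1+s)^{-k/2}\le C\Lambda(\log n).
\]
If $d\ne2k$, the shell of radius $\rho$ contributes at most $C\rho^kh(\rho)^{-m}$. This is at most $C\rho^{-1/2}$ when $d>2k$, and at most $Cn^{2k-d}(\rho/n)^{1/2}$ when $d<2k$. So \eqref{green} holds in all cases.

A set $Z$ is determined by its ordered tree together with the positions of the vertices, and there are at most $4^p$ ordered rooted trees with $p$ vertices. For a fixed tree, sum \eqref{ppoint} over the positions in reverse depth-first order. The factor belonging to $l$ involves only $l$ and vertices before it in depth-first order, so \eqref{green} applies at each stage. The root has at most $Cn^k$ positions. Thus
\[
\sum_{Z\subset\cN',\,|Z|=p}\pr(Z\subset\cN)\le C^pn^{2k-d}(\mu_n^*)^{-2(p-1)}.
\]
For $\lambda\le c(\mu_n^*)^2$ we conclude that
\[
\E\big[e^{\lambda|\cN\cap\cN'|}\mid\cN'\big]=\sum_{Z\subset\cN'}(e^\lambda-1)^{|Z|}\,\pr(Z\subset\cN)\le1+C\lambda n^{2k-d}.
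\]
Take for $\Gamma$ the first crossing surface, in some fixed order, with $V(\Gamma)\subset\cN$. It exists by Lemma \ref{geom}(d). \qed

\subsubsection{Proof of the lower bound in Theorem \ref{main}}
Let $W$ be the density with respect to $\pr_0$ of the mixture of the $\pr_\Gamma$ under the law of Theorem \ref{EIT}. A Gaussian integration gives $\E_0W^2=\E\exp(\mu_n^2|V(\Gamma)\cap V(\Gamma')|)$. For $\mu_n\le c\mu_n^*$, every test therefore satisfies
\[
\gamma(T_n)\ge1-\tfrac12\E_0|W-1|\ge1-\tfrac12\sqrt{\E_0W^2-1}\ge1-C\mu_nn^{k-d/2}.
\]
The last term tends to zero in each case of the theorem. \qed

\section{Proof of the supporting results}

\subsection{Proof of Proposition \ref{test}}\label{s:test}
Here constants may depend on $K$, but not on $C_K$. Let $S$ be a $K$-piece, given by $f$. By Kirszbraun's theorem and repeated reflection, extend $f$ to a $K$-Lipschitz map from $\R^k$ to $[0,N]^k$ with period $2N$ in each variable. Let $\cA$ be the set of $k\times k$ matrices with entries in $\ell^{-1/2}\Z\cap[-K,K]$.

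Given an integer $t$, a dyadic subcube of $[0,N)^k$ has \emph{depth} $j$ if its side is $2^{t-j}$. We put
\[
\eta_j=2^{t-j}\sqrt{(j+1)/\ell}.
\]
We write $3P$ for the cube concentric with $P$ and three times as wide.

\begin{lem}\label{flat}
There are an integer $t\in[\ell/2,3\ell/4]$, matrices $A_Q\in\cA$ for the cubes $Q$ of depth $0$, and affine maps $a_P$ for the cubes $P$ of depth $0\le j\le\ell/4$, such that $a_P$ has linear part $A_Q$ whenever $P\subset Q$, and
\begin{equation}\label{flateq}
\sum_{P\text{ of depth }j}\int_{3P}|f-a_P|^2\le CN^k\eta_j^2\qquad(0\le j\le\ell/4).
\end{equation}
\end{lem}

\begin{proof}
We use Fourier series and normalized $L^2$ norms on the torus of side $2N$. For $s\in\Z$ let $e_s=\sum_{2^{-s}\le|\xi|<2^{1-s}}|\xi|^2|\hat f(\xi)|^2$. Then $\sum_se_s\le C$. By the weak type maximal inequality on $\Z$, there is $t\in[\ell/2,3\ell/4]$ with
\[
\sum_{|s-t|\le j}e_s\le C(j+1)/\ell\qquad\text{for all }j\ge0 .
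\]
Define $g$ by $\hat g(\xi)=e^{-4^t|\xi|^2}\hat f(\xi)$. It is $K$-Lipschitz. Let $r=2^{t-j}$ and $|u|_\infty\le2r$. The function $f(\cdot+u)-f-(Dg)u$ is obtained from $f$ by a multiplier of modulus at most $Cr|\xi|\min\{2^t|\xi|,1,(r|\xi|)^{-1}\}$. Hence
\[
\|f(\cdot+u)-f-(Dg)u\|^2\le Cr^2\sum_se_s\min\{4^{t-s},1,4^{s-t+j}\}\le C\eta_j^2 .
\]
In the same way $\|D^2g\|^2\le C4^{-t}/\ell$. Let $A_Q\in\cA$ be nearest to $\av_QDg$. The Poincar\'e inequality gives $\sum_Q\int_Q|Dg-A_Q|^2\le CN^k/\ell$. Therefore
\[
\sum_Q\int_Q|f(x+u)-f(x)-A_Qu|^2\,dx\le CN^k\eta_j^2 .
\]
Set $a_P(x')=\av_{x\in P}[f(x)+A_Q(x'-x)]$. Averaging the last display over $|u|_\infty\le2r$ and using Jensen's inequality gives \eqref{flateq}.
\end{proof}

Let $F$ be a dyadic cube of side $\rho\le\eta_j$, and let $P\supset F$ have depth $j$. Put $\delta_j(F)=\eta_j^{-1}\sup_F|f-a_P|$. Since $f-a_P$ is $C$-Lipschitz, \eqref{flateq} yields
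\begin{equation}\label{delta}
\av_{F\text{ of side }\rho}\ \delta_j(F)^2\le C_1 ,
\end{equation}
where we may assume $C_1\ge1$.

\subsubsection{The case $k\ge3$: a scan}
Put $T=2^{\ell-t}\ge2^{\ell/4}$. We may round the constant terms so that $a_Q(0)\in\eta_0\Z^k$ for every $Q$ of depth $0$, as this affects only the constants in \eqref{flateq} and \eqref{delta}. Then $a_Q$ maps $2^t\Z^k$ into $\eta_0\Z^k$, and $|a_Q(0)|\le CN$. By \eqref{flateq} and the equivalence of norms on affine maps,
\[
\sum_{Q,Q'\text{ adjacent}}\sup_Q|a_Q-a_{Q'}|^2\le C\eta_0^2T^k .
\]
Call any system $(a_Q)$ with linear parts in $\cA$ and with these properties \emph{admissible}. Such a system is determined by one of its maps, for which there are at most $e^{C\ell}$ choices, and by the values of $(a_Q-a_{Q'})/\eta_0$ at the corners of $Q$ for adjacent $Q,Q'$. These values form an integer vector whose dimension and squared norm are at most $CT^k$. So there are at most $e^{CT^k}$ admissible systems for a given $t$.

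To an admissible system associate the set
\[
\mathcal T=\bigcup_Q\big\{(x,y)\in[N]^d:x\in Q,\ |y-a_Q(x)|\le\sqrt{2KC_1}\,\eta_0\big\}.
\]
It has at most $CN^k\eta_0^k$ nodes. For the system coming from $f$, it contains at least $N^k/(2K)$ points of $S$, by \eqref{delta} with $\rho=1$.

Reject if $\sum_{v\in\mathcal T}Y_v>\nu N^k/(4K)$ for some $t\in[\ell/2,3\ell/4]$ and some admissible system. The noise in one such sum exceeds this threshold in absolute value with probability at most
\[
2\exp(-c\nu^2N^k\eta_0^{-k})=2\exp(-c\nu^2\ell^{k/2}T^k)\le2\exp(-cC_K^2T^k),
\]
because $\Lambda(\ell)\asymp\ell^{k/2}$ for $k\ge3$. For large $C_K$ this proves (b), and a union bound proves (a).

\subsubsection{The case $k\le2$: iterated quadratic forms}
\emph{The statistics.} Put $g_j=(\ell/(j+1))^{k/2}$ and $i_0=\lceil3\log_2\ell\rceil$. Choose intervals of integers $D_1,\dots,D_{i_0}$ in $(\sqrt\ell,\ell/4]$, arranged from right to left and separated by gaps of length at least $\ell^{1/4}$, with
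\[
G_i:=\sum_{j\in D_i}g_j\ge c\Lambda(\ell)/i^2 .
\]
This is possible because $k\le2$. Indeed, the whole range has weight at least $c\Lambda(\ell)$ and each $g_j$ in it is at most $\sqrt\ell$, so gaps and rounding cost only $O(\ell^{3/4}\log\ell)$.

Fix $t\in[\ell/2,3\ell/4]$ and $A\in\cA$. Let $\rho_0=1$ and $\rho_i=2^{t-\min D_i}$. We define a variable $\zeta_B$ for each dyadic cube $B\subset[N]^d$ of side $\rho_i$, by induction on $i$. For single nodes put $\zeta_v=(Y_v+\sqrt{-1}\,Y_v')/\sqrt2$, where the $Y_v'$ are artificial independent standard Gaussians.

Let $i\ge1$, let $B$ have side $\rho_i$, and for $j\in D_i$ write
\[
n_j=(2^{t-j}/\rho_{i-1})^k,\qquad \bar n=(\rho_i/\rho_{i-1})^k .
\]
Note that $n_j\ge2^{\ell^{1/4}}$ and $\eta_j\ge\rho_{i-1}$. Group the dyadic subcubes of $B$ of side $\rho_{i-1}$ into \emph{$j$-plates}: a subcube with lowest corner $(x,y)$ is classified by the cube of depth $j$ containing $x$ and by the vector $\lfloor(y-Ax)/\eta_j\rfloor$. A $j$-plate contains at most $Cn_j^2/g_j$ subcubes. Set
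\begin{equation}\label{zeta}
\zeta_B=\frac1{C_2\bar n\sqrt{G_i}}\sum_{j\in D_i}\frac{g_j}{n_j}\sum_{\substack{B'\ne B''\\ \text{in the same $j$-plate}}}\zeta_{B'}\zeta_{B''}.
\end{equation}
The matrix of the double sum has $\bar n^2$ rows. In each row the squares of the entries add up to at most
\[
C\sum_{j\le j'}\frac{g_j}{n_j}\,\frac{g_{j'}}{n_{j'}}\,\frac{n_{j'}^2}{g_{j'}}=C\sum_{j\le j'}g_j\frac{n_{j'}}{n_j}\le CG_i .
\]
So for a suitable constant $C_2$, induction gives $\E\zeta_B=0$ and $\E|\zeta_B|^2\le1$ when all means vanish.

We reject if $|\zeta_B|\ge e^{\ell^2}$ for some $t$, some $A$ and some $B$ of side $\rho_{i_0}$. There are at most $e^{C\ell}$ such statistics, so (a) follows from Chebyshev's inequality.

\emph{Growth of the means.} Assume the hypothesis of (b). Take $t$ from Lemma \ref{flat}, and use the matrix $A_Q$ for all cubes $B$ lying above $Q$. Each $\zeta_B$ is a multilinear polynomial in the $\zeta_v$ with nonnegative coefficients, so $\E\zeta_B\ge0$. Put
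\[
p_i=4^{-i}/K,\qquad\nu_0=\nu/\sqrt2,\qquad\nu_i=c_1p_{i-1}^3\sqrt{G_i}\,\nu_{i-1}^2,
\]
with $c_1$ a small constant. Call a dyadic cube $F\subset[0,N)^k$ of side $\rho_i$ \emph{good} if some dyadic cube $B$ of the same side above $F$ meets $S$ and has $\E\zeta_B\ge\nu_i$. Fix one such $B$ and call it the \emph{witness} of $F$. We claim that a fraction at least $p_i$ of the cubes of side $\rho_i$ are good. This is clear for $i=0$.

Assume the claim for $i-1$ and write $p=p_{i-1}$. Retain those good cubes $F$ of side $\rho_{i-1}$ for which
\[
\sum_{j\in D_i}g_j\delta_j(F)^2\le2C_1G_i/p .
\]
By \eqref{delta}, they form a fraction at least $p/2$ of all cubes of that side. So a fraction at least $p/4$ of the cubes of side $\rho_i$ contain at least $p\bar n/4$ retained cubes. Fix one of them. Since $f$ is Lipschitz, $S$ meets at most $C$ dyadic cubes of side $\rho_i$ above it. One of these, say $B$, therefore contains the witnesses of $q\ge cp\bar n$ retained cubes.

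Let $q_j$ be the number of these $q$ cubes with $\delta_j(F)^2\le4C_1/p$. Markov's inequality gives $\sum_jg_jq_j\ge G_iq/2$, and hence $\sum_jg_jq_j^2\ge G_iq^2/4$. If $F$ is counted by $q_j$ and $P\supset F$ has depth $j$, the corner $(x,y)$ of its witness satisfies
\[
|y-A_Qx-a_P(0)|\le Cp^{-1/2}\eta_j .
\]
As $k\le2$, these $q_j$ witnesses occupy at most $C\bar n/(pn_j)$ of the $j$-plates. By the Cauchy--Schwarz inequality, at least $cpn_jq_j^2/\bar n-q_j$ ordered pairs of distinct witnesses share a $j$-plate. The double sum in \eqref{zeta} thus has mean at least
\[
\nu_{i-1}^2G_iq\Big(\frac{cpq}{\bar n}-2^{-\ell^{1/4}}\Big)\ge c\,\nu_{i-1}^2G_ip^3\bar n ,
\]
where we used $p\ge c\ell^{-6}$. For small $c_1$ this gives $\E\zeta_B\ge\nu_i$, and the claim follows.

The numbers $v_i=\nu_i\sqrt{\Lambda(\ell)}$ satisfy $v_i\ge e^{-Ci}v_{i-1}^2$. Hence
\[
2^{-i}\log v_i\ge\log(C_K/\sqrt2)-C\sum_{s\ge1}s2^{-s}\ge1
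\]
if $C_K$ is large. In particular $\nu_{i_0}\ge e^{\ell^3/2}$.

\emph{From means to probabilities.} Let $B$ be a witness of side $\rho_{i_0}$. Write $\zeta_B=\Pi(\theta+\xi)$, where $\Pi$ is a polynomial, $\theta$ is the vector of means of the $\zeta_v$, and $\xi$ is a standard complex Gaussian vector. The law of $\xi$ is unchanged by multiplication by a complex number of modulus one. Jensen's formula for the polynomial $s\mapsto\Pi(\theta+s\xi)$ therefore gives
\[
\E\log^+|\zeta_B|\ge\log\Pi(\theta)=\log\E\zeta_B\ge\ell^3/2 .
\]
On the other hand, $\Pi$ is multilinear and homogeneous of degree $2^{i_0}\le2\ell^3$, and the squares of its coefficients sum to at most $1$. By the Cauchy--Schwarz inequality,
\[
\E|\zeta_B|^2\le\big(N^d(1+e^{2\ell^2})\big)^{2\ell^3}\le e^{C\ell^5},
\]
so $\E(\log^+|\zeta_B|)^2\le C\ell^{10}$. Consequently
\[
\ell^3/2\le\ell^2+C\ell^5\,\pr\big(|\zeta_B|\ge e^{\ell^2}\big)^{1/2},
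\]
and this probability is at least $c\ell^{-4}$. There are at least $c\ell^{-6}2^{\ell/4}$ disjoint witnesses of side $\rho_{i_0}$, and their statistics are independent. So the test accepts with probability at most $\exp(-c\ell^{-10}2^{\ell/4})$. This proves (b). \qed

\subsection{Proof of Proposition \ref{structure}}\label{s:structure}
Encode a set $G$ of $k$-cells by the functions $G_I(x)=\mathbf 1\{x+[0,1]^I\in G\}$, with values in $\Z/2$. Let $|G(x)|$ be the number of $I$ with $G_I(x)=1$, and let $\tau_j$ be the shift $\tau_j\varphi(x)=\varphi(x-e_j)$. Absence of boundary is expressed by the \emph{cycle equations}
\begin{equation}\label{cycle}
\sum_{j\notin J}(1+\tau_j)G_{J\cup\{j\}}=0\qquad(|J|=k-1).
\end{equation}
A crossing surface satisfies them at every $x\in\Z^d$ with $0<x_1,\dots,x_k<n$.

For an integer $R\ge1$ put
\[
\sigma_j^R=1+\tau_j+\dots+\tau_j^{R-1},\qquad G^R_I=\Big(\prod_{j\notin I}\sigma_j^R\Big)G_I .
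\]
Thus $G_I^R(x)$ is the parity of the intersection of $G$ with a transversal $m$-cube of side $R$. Apply $\prod_{j\notin J}\sigma_j^R$ to \eqref{cycle} and use $(1+\tau_j)\sigma_j^R=1+\tau_j^R$. This shows that for each $z$, the set of cells $\widetilde G(v)=G^R(z+Rv)$ again satisfies the cycle equations. From the definition,
\begin{equation}\label{semigroup}
\widetilde G^{\,N}(v)=G^{RN}(z+Rv).
\end{equation}

\begin{lem}\label{slices}
Let $N\ge2$, and let $G$ satisfy \eqref{cycle} on $[-2N,2N)^d$. Put
\[
a=\av_{x\in[N]^d}|G^N(x)|,\qquad M=N^{-k}\sum_{x\in[-2N,2N)^d}|G(x)| .
\]
\begin{itemize}
\item[(a)] Each $G^N_I$ changes value across at most $CMN^{d-1}$ edges of $[N]^d$, and $a^{1-1/d}\le CM$.
\item[(b)] For every $\theta\ge1$ there is $K_0=K_0(d,\theta)$ such that, if $a\ge1/\theta$ and $M\le\theta$, then the set $\{x\in[-2N,2N)^d:|G(x)|>0\}$ contains a copy of a $K_0$-piece of size $N$.
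\end{itemize}
\end{lem}

\begin{proof}
(a) If $j\notin I$, then $(1+\tau_j)G_I^N=(1+\tau_j^N)\prod_{l\notin I\cup\{j\}}\sigma_l^N\,G_I$. If $j\in I$, equation \eqref{cycle} with $J=I\setminus\{j\}$ gives
\[
(1+\tau_j)G_I^N=\sum_{l\notin I}(1+\tau_l^N)\prod_{l'\notin I\cup\{l\}}\sigma_{l'}^N\;G_{J\cup\{l\}} .
\]
In both formulas a cell of $G$ contributes at no more than $2N^{m-1}$ points. This proves the first assertion. Similarly a cell contributes to $G^N$ at $N^m$ points, so $a\le M$.

The isoperimetric inequality in the grid \cite{BL} states that a set $\Omega\subset[N]^d$ with $|\Omega|\le N^d/2$ has at least $c|\Omega|^{1-1/d}$ boundary edges inside $[N]^d$. If $M\le1/2$, apply it to the sets $\{G_I^N=1\}$. If $M>1/2$, use $a\le2^d$.

(b) Let $\delta=2^{-d}/\theta$. After permuting coordinates, $G_I^N=1$ on a fraction at least $\delta$ of $[N]^d$ for $I=\{1,\dots,k\}$. Put $\mathcal Y=\Z^m\cap[-N,N)^m$. For $x\in[N]^k$ consider the slice
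\[
A_x=\{y\in\mathcal Y:G_I(x,y)=1\}.
\]

\emph{Step 1: the slices are Lipschitz on a large set.} For $A,A'\subset\mathcal Y$, let $D(A,A')$ be the least size of a set of edges of $\Z^m$ whose odd-degree vertices in $\mathcal Y$ are exactly $A\triangle A'$. This is a metric. By \eqref{cycle}, the edges $\{y,y+e_l\}$ that meet $\mathcal Y$ and have $G_{(I\setminus\{j\})\cup\{l\}}(x,y)=1$ form such a set for $A_x$ and $A_{x-e_j}$. So the function $g(x)=\sum_{x'\sim x}D(A_x,A_{x'})$, summed over the neighbors in $[N]^k$, has average at most $C\theta$.

Let $g^*$ be its Hardy--Littlewood maximal function on $[N]^k$. Every real function $\varphi$ whose discrete gradient is bounded by $g$ satisfies
\[
|\varphi(x)-\varphi(x')|\le C|x-x'|\big(g^*(x)+g^*(x')\big).
\]
This standard inequality (see \cite{Ha}) follows by summing the Poincar\'e inequality over cubes shrinking geometrically to $x$ and to $x'$. Apply it to $\varphi=D(A_{\cdot},A_{x'})$. By the weak type inequality and Markov's inequality, there are $q=q(d,\theta)\ge1$ and a set $E_0\subset[N]^k$, omitting at most $\delta N^k/4$ points, such that
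\[
|A_x|\le q,\qquad D(A_x,A_{x'})\le q|x-x'|\qquad(x,x'\in E_0).
\]

\emph{Step 2: a window in which the slices are odd.} For $y\in[N]^m$ let $W_y=y-[N]^m\subset\mathcal Y$. Then $G^N_I(x,y)$ is the parity of $|A_x\cap W_y|$. Call a point \emph{marginal} for $W_y$ if its closed $\ell^1$ ball of radius $\kappa N$ meets both $W_y$ and its complement. A given point is marginal for a fraction at most $C\kappa$ of the $y$. Take $\kappa=c\delta/q$. By averaging, there are a window $W=W_y$ and a set $E_1\subset E_0$ with $|E_1|\ge\delta N^k/2$ such that, for $x\in E_1$, the set $B_x=A_x\cap W$ has odd size and $A_x$ has no marginal point.

For finite sets $B,B'\subset\Z^m$ of odd size, let $D_0(B,B')$ be the least size of an edge set whose odd-degree vertices are exactly $B\triangle B'$. This is a metric. It equals the least $\ell^1$ length of a perfect matching of $B\triangle B'$.

Let $x,x'\in E_1$. An optimal edge set for $D(A_x,A_{x'})$ is an edge-disjoint union of paths that pair up its odd-degree vertices, and each path has an end in $A_x\triangle A_{x'}$. If $q|x-x'|\le\kappa N$, each path lies entirely inside or entirely outside $W$. The paths inside show that $D_0(B_x,B_{x'})\le q|x-x'|$. For the other pairs use $D_0(B_x,B_{x'})\le qmN$. In all cases
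\begin{equation}\label{D0}
D_0(B_x,B_{x'})\le q'|x-x'|,\qquad q'=q'(d,\theta).
\end{equation}

\emph{Step 3: selecting one point from each slice.} For $\omega\in[-\frac12,\frac12]^m$ and $y\in\Z^m$ put
\[
\Psi_x(y)=D_0(B_x,\{y\})+\langle\omega,y\rangle .
\]
For every $y$ there is $u\in B_x$ with $D_0(B_x,\{y\})=D_0(B_x,\{u\})+|y-u|_1$. Indeed, take $u=y$ if $y\in B_x$, and otherwise take the partner of $y$ in an optimal matching. For this $u$,
\begin{equation}\label{partner}
\Psi_x(y)\ge\Psi_x(u)+\tfrac12|y-u|_1 .
\end{equation}
Let $\alpha=1/(2mq^2)$. If $\omega$ is uniform and $u\ne u'$, then $|\Psi_x(u)-\Psi_x(u')|<\alpha|u-u'|_1$ has probability at most $2m\alpha$. So we can fix $\omega$ and a set $E\subset E_1$, with $|E|\ge|E_1|/2$, such that this inequality holds for no pair in $B_x$ when $x\in E$.

For $x\in E$ let $f(x)$ minimize $\Psi_x$ over $B_x$. With \eqref{partner} we obtain
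\[
\Psi_x(y)\ge\Psi_x(f(x))+\alpha|y-f(x)|_1\qquad\text{for all }y\in\Z^m .
\]
Use this at $y=f(x')$, exchange $x$ and $x'$, and add. Since $|\Psi_x-\Psi_{x'}|\le D_0(B_x,B_{x'})$, the result is
\[
\alpha|f(x)-f(x')|_1\le D_0(B_x,B_{x'}).
\]
By \eqref{D0}, $f$ is $(q'/\alpha)$-Lipschitz. Its graph lies in $[N]^k\times W$ and is the required piece.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
Assume that (b) fails, with $K$ large. A \emph{block of level $i$} is a cube $Q=z+[R_i]^d$ with $z\in R_i\Z^d$. Put
\[
a(Q)=\av_{x\in Q}|\Gamma^{R_i}(x)|,\qquad w(Q)=R_i^{-k}\sum_{x\in z+[-3R_i,3R_i)^d}|\Gamma(x)| .
\]
The \emph{children} of $Q$ are the blocks of level $i-1$ in $z+[-2R_i,2R_i)^d$. We consider only the blocks of level $i_*$ lying above $[n/3,2n/3]^k$, and their descendants. All points involved are then within horizontal distance $C\sqrt n$ of this region, so the cycle equations hold wherever we use them.

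With $\vartheta=1-1/(2d)$, we prove by induction on the level $i$ that
\begin{equation}\label{gain}
w(Q)\ge2^ia(Q)^\vartheta .
\end{equation}
At level $0$ this holds because $a(Q)$ is an integer and $w(Q)\ge a(Q)$. Suppose that it holds at level $i$ and fails for a block $Q$ of level $i+1$, with corner $z$. Write $R=R_i$, $N=N_i$ and $a=a(Q)$, so that $w(Q)<2^{i+1}a^\vartheta$ and $a>0$.

The children of $Q$ are $P_v=z+Rv+[R]^d$ for $v\in[-2N,2N)^d$. The regions defining the $w(P_v)$ lie in the one defining $w(Q)$, and cover each point at most $6^d$ times. The induction hypothesis therefore gives
\begin{equation}\label{Mprime}
M':=N^{-k}\sum_va(P_v)^\vartheta\le6^d2^{-i}w(Q)\le Ca^\vartheta .
\end{equation}
For $u\in[R]^d$ let $G_u(v)=\Gamma^R(z+u+Rv)$, and let $a_u,M_u$ be the quantities of Lemma \ref{slices} for $G_u$. By \eqref{semigroup} and the bound $a(P_v)\le2^d$,
\[
\av_ua_u=a,\qquad\av_uM_u=N^{-k}\sum_va(P_v)\le CM' .
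\]

We first show that $a_u$ depends little on $u$. Apply Lemma \ref{slices}(a) to $\Gamma$ at scale $RN$. It gives $a^{1-1/d}\le Cw(Q)\le C2^ia^\vartheta$. Hence $a^{-1/(2d)}\le C2^i$, and so $w(Q)\le C4^ia$. It also shows that each $\Gamma_I^{RN}$ changes value across at most $Cw(Q)(RN)^{d-1}$ edges of $Q$. The $L^1$ Poincar\'e inequality on each $P_v\subset Q$ now yields
\[
\av_u|a_u-a|\le Cw(Q)/N\le C4^ia/N\le a/4,
\]
since $N\ge K4^{i_*}$. So $a_u\ge a/2$ for at least half of the $u$.

For these $u$, Lemma \ref{slices}(a) gives $M_u\ge ca^{1-1/d}$. Averaging and using \eqref{Mprime}, we find $a^{1-1/d}\le Ca^\vartheta$. Hence $a\ge c$. Also $M'\le C$, by \eqref{Mprime}.

For $\kappa\in(0,1)$ let $M_u^\kappa$ be the part of the sum $M_u$ coming from those $v$ with $a(P_v)<\kappa$. Then $\av_uM_u^\kappa\le\kappa^{1/(2d)}M'$. By Markov's inequality, some $u$ satisfies
\[
a_u\ge c,\qquad M_u\le C,\qquad M_u^\kappa\le C\kappa^{1/(2d)},
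\]
with constants independent of $\kappa$. Lemma \ref{slices}(b) provides a copy $S$ of a $K_0$-piece on which $|G_u|>0$, where $K_0=K_0(d)$. Choose $\kappa$ so that $C\kappa^{1/(2d)}\le1/(2K_0)$. Then at least half of the $v\in S$ have $a(P_v)\ge\kappa$, and hence $w(P_v)\ge2^i\kappa$.

For each such $v$, one of the $6^d$ blocks that make up $w(P_v)$ contains at least $c2^iR^k$ nodes of $V(\Gamma)$. The offset of this block from $P_v$ is the same for a fraction at least $6^{-d}$ of these $v$. This gives (b) if $K$ is large, contrary to our assumption. So \eqref{gain} holds at all levels.

Finally let $R=R_{i_*}$ and $I=\{1,\dots,k\}$. By condition (ii), for each $x\in[n]^k$ the sum of $\Gamma_I^R(x,y)$ over any residue class of $y$ modulo $R$ is odd. So the numbers $a(Q)$ add up to at least $1$ in each vertical column of blocks of level $i_*$. There are at least $c(n/R)^k$ columns under consideration. Summing \eqref{gain} and using $a(Q)^\vartheta\ge ca(Q)$, we get $\sum_x|\Gamma(x)|\ge c2^{i_*}n^k$. This implies (a).
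\end{proof}

\subsection{Proof of Lemma \ref{geom}}\label{s:geom}
(a) The map $\phi_i^{-1}$ moves points by at most $Ch_i$, and $\sum_{i>j}h_i\le Ch_j$.

(b) We follow Federer's estimate for the reach of a deformed set \cite[\S4]{Fe}. Let $\kappa_j$ be the least constant such that
\begin{equation}\label{kappa}
\dist(y-x,T_x\Sigma_j)\le\kappa_j|y-x|^2,\qquad\dist(v,T_x\Sigma_j)\le\kappa_j|y-x|\,|v|
\end{equation}
for all $x,y\in\Sigma_j$ and $v\in T_y\Sigma_j$. Then $\kappa_0=0$. For $\Phi=\phi_j^{-1}$, Taylor's formula gives
\begin{align*}
\Phi(y)-\Phi(x)&=D\Phi(x)(y-x)+O\big(\beta_j|y-x|^2/r_j\big),\\
D\Phi(y)v&=D\Phi(x)v+O\big(\beta_j|y-x|\,|v|/r_j\big).
\end{align*}
Since $\Phi$ is $(1+C\beta_j)$-bi-Lipschitz, it follows that $\kappa_j\le(1+C\beta_j)\kappa_{j-1}+C\beta_j/r_j$. If $1+Cb\le e^{\eps/4}$, the last inequality in \eqref{param} yields $\kappa_j\le C\beta_j/r_j$.

(c) Let $x,y\in\Sigma_{j-1}$, and let $x',y'$ be nearest points to them on $\Sigma_j$. The vectors $x-x'$ and $y-y'$ are normal to $\Sigma_j$ and have length at most $Ch_j$. By (b),
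\begin{align*}
|x'-y'|^2&=\langle x'-y',x-y\rangle+\langle y'-x',x-x'\rangle+\langle x'-y',y-y'\rangle\\
&\le|x'-y'|\,|x-y|+C\beta_j^2|x'-y'|^2 .
\end{align*}
So the nearest point map $\pi_j:\Sigma_{j-1}\to\Sigma_j$ is well defined and $(1+C\beta_j^2)$-Lipschitz. It is also onto. Indeed, identify both surfaces with $\Sigma_0\cong\R^k$ through the maps $\phi_i$. Then $\pi_j$ becomes a continuous self-map of $\R^k$ at bounded distance from the identity, and Brouwer's theorem applies. By \eqref{param}, each composition $\pi_j\circ\dots\circ\pi_{i+1}$ is a $C$-Lipschitz surjection from $\Sigma_i$ to $\Sigma_j$ that moves points by at most $Ch_i$.

Let $i\le j$ be the first index with $h_i\le r$, or $i=j$ if there is none. Then $\Sigma_j\cap B(z,r)$ is contained in a $C$-Lipschitz image of $\Sigma_i\cap B(z,Cr)$. If $i=0$, the latter set lies in a plane. Otherwise $r\le Ch_i$, so $\kappa_ir\le Cb^2$. The two inequalities in \eqref{kappa} then show that every chord of $\Sigma_i\cap B(z,Cr)$ makes an angle at most $Cb^2$ with one fixed tangent space. So this set is part of a $1$-Lipschitz graph over a $k$-plane. The covering bound follows in both cases.

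(d) Write $\Sigma=\Sigma_{j_*}$. By Sard's theorem there is $\xi\in(0,1)^d$ such that $\Sigma$ is transverse to all cells of the shifted lattice $\xi+\Z^d$. Let $G_I(x)$ be the parity of the number of points in which $\Sigma$ meets the $m$-cube $x+\xi-[0,1]^{I^c}$.

The cubes that occur in \eqref{cycle} are the faces of the $(m+1)$-cube $x+\xi-[0,1]^{J^c}$. The surface meets that cube in a compact one-dimensional manifold, which has an even number of endpoints. So $G$ has no boundary. The projection of $\Sigma$ to $\R^k$ is proper and has degree one mod $2$, since $\Sigma$ is a bounded perturbation of $\Sigma_0$. This gives (ii). Every corner of a cell of $G$ is within distance $\sqrt d$ of $\Sigma$. By (a), its last $m$ coordinates lie in $[n/4,3n/4]$ if $b$ is small. The cells of $G$ contained in $[0,n]^d$ therefore form a crossing surface whose nodes lie in $\cN$. \qed

\subsection{Proof of Proposition \ref{hit}}\label{s:hit}
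We need one estimate for a random walk on the sphere.

\begin{lem}\label{sphere}
Let $O_1,\dots,O_s$ be independent $\beta$-rotations, with $s\beta^2\le1$. For every $A\ge1$, every unit vector $e$ and every $k$-dimensional subspace $T$,
\[
\pr\big(\dist(O_1\cdots O_se,T)\le A\beta\big)\le C(d,A)\,(1+s)^{-m/2}.
\]
\end{lem}

\begin{proof}
We may assume that $s\ge2$ and, after conditioning on one rotation, that $s$ is even. Put $\sigma=\beta\sqrt s\le1$.

The transition operator $P$ of the walk on the unit sphere commutes with the orthogonal group. It therefore acts as a scalar $\lambda_l$ on the spherical harmonics of degree $l$. On this space a rotation through $\alpha$ in a fixed plane has eigenvalues $e^{\sqrt{-1}\,q\alpha}$, with $|q|\le l$. The average of $q^2$ over these eigenvalues is $l(l+d-2)/\binom d2$, because the Laplacian is the sum of the squares of $\binom d2$ conjugate generators. So a fixed positive fraction of them have $|q|\ge cl$. Taking traces, $\lambda_l$ is the average of $\sin(q\beta)/(q\beta)$. Hence
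\[
|\lambda_l|\le\exp\big(-c\min\{1,l^2\beta^2\}\big).
\]

Let $\mathsf H$ be the heat operator of the sphere at time $\beta^2$. The Markov operator $P^{s/2}\mathsf H$ has a symmetric density, which is bounded by
\[
C\sum_{l\ge0}(l+1)^{d-2}|\lambda_l|^{s/2}e^{-l^2\beta^2}\le C\sigma^{1-d}.
\]
The steps of the walk have length at most $\beta$ and conditional mean $O(\beta^2)$, and $s\beta^2\le\sigma$. By Azuma's inequality and the Gaussian tails of Brownian motion, this density gives mass at most $Ce^{-cu^2}$ to displacements larger than $u\sigma$.

Any intermediate point is at distance at least $|x-y|/2$ from $x$ or from $y$. So the density of $P^s\mathsf H^2=(P^{s/2}\mathsf H)^2$ at $(x,y)$ is at most $C\sigma^{1-d}\exp(-c|x-y|^2/\sigma^2)$. For $u\ge1$, the points of the sphere within $(A+1)\beta$ of $T$ and within $u\sigma$ of $e$ have measure at most $C(d,A)\beta^m(u\sigma)^{k-1}$. Thus $P^s\mathsf H^2$, started from $e$, gives the $(A+1)\beta$-neighborhood of $T$ mass at most $C(d,A)(\beta/\sigma)^m$. Since $\mathsf H^2$ moves a point by less than $\beta$ with probability at least $c$, the lemma follows.
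\end{proof}

\begin{proof}[Proof of Proposition \ref{hit}]
Move the origin to $z$, and condition on $\cF_j$ throughout. Call step $i$ \emph{rigid} if it has a center $u$ with $|u|\le r_i/2$ and if $|\phi_i(0)|\le h_i/2$. Such a center exists with probability $2^dp_0$. Given $u$ and $O_u$, the vector $\phi_i(0)=t_u-(O_u-\mathrm{Id})u$ is uniform in a ball of radius $h_i$ that contains $B(0,h_i/2)$. So the steps are rigid independently, each with probability $p_0$. Given that step $i$ is rigid,
\begin{equation}\label{rigid}
\phi_i(x)=O_ix+t_i\qquad\text{on }B(0,r_i/2),
\end{equation}
where $O_i$ is a $\beta_i$-rotation and $t_i$ is independent of it and uniform in $B(0,h_i/2)$.

\emph{One point.} Condition on $i$ being the first rigid step in $(j,j']$, on $\cF_{i-1}$ and on $O_i$. Put
\[
\psi=\phi_{i+1}\circ\dots\circ\phi_{j'},\qquad t=O_i^{-1}t_i,\qquad\Sigma'=O_i^{-1}\Sigma_{i-1}.
\]
By \eqref{local} and \eqref{rigid}, the event $H(0,j')$ says that $\psi(x)+t\in\Sigma'$ for some $|x|\le C_0h_{j'}$. For fixed $t$, the maps $\psi(\cdot)+t$ and $\psi(\cdot+t)$ have the same law. So the conditional probability of $H(0,j')$ equals that of
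\[
\dist\big(t,\psi^{-1}(\Sigma')\big)\le C_0h_{j'},
\]
where $t$ is uniform in $B(0,h_i/2)$ and independent of $\psi$. Lemma \ref{geom}(c) applies to $\psi^{-1}(\Sigma')$: rotate the initial plane, conjugate the earlier maps by $O_i$, and replace $\phi_i$ by the identity. The probability is therefore at most
\[
C(h_i/h_{j'})^k(h_{j'}/h_i)^d=C(h_{j'}/h_i)^m .
\]
Summing over $i$, and adding the probability that no step is rigid, we get
\[
\pr\big(H(0,j')\mid\cF_j\big)\le C\sum_{i=j+1}^{j'}(1-p_0)^{i-j-1}(h_{j'}/h_i)^m+(1-p_0)^{j'-j}.
\]
Since $h_j/h_i\le e^{2\eps(i-j)}$ and $2\eps m\le p_0/16$, this proves \eqref{one}.

\emph{Two points.} Now $d=2k$, so all the $\beta_i$ are equal to some $\beta$, and $j_*\beta^2\le1$ for small $b$. Condition on the set of rigid steps in $(j,j']$, and let $s$ be its size. For a rigid step let $\tilde\phi_i$ be translation by $t_i$. For any other step let $\tilde\phi_i=\phi_i$ and $O_i=\mathrm{Id}$. All the $\tilde\phi_i$ and $O_i$ are conditionally independent. Rigidity is a rotation invariant event, so the law of each $\tilde\phi_i$ is invariant under conjugation by rotations about the origin.

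Put $O_{<i}=O_{j+1}\cdots O_{i-1}$ and $O=O_{j+1}\cdots O_{j'}$. By \eqref{local} and \eqref{rigid}, on the ball $B=B(0,r_{j'}/4)$ we have
\[
\phi_{j+1}\circ\dots\circ\phi_{j'}=\tilde\phi_{j+1}\circ O_{j+1}\circ\dots\circ\tilde\phi_{j'}\circ O_{j'}=\tilde\psi\circ O,
\]
where $\tilde\psi$ is the composition of the maps $O_{<i}\circ\tilde\phi_i\circ O_{<i}^{-1}$, in the same order. Given all the $O_i$, the law of $\tilde\psi$ does not depend on them. Hence the set
\[
\widetilde\Sigma:=O(\Sigma_{j'}\cap B)=B\cap\tilde\psi^{-1}(\Sigma_j)
\]
is independent of $O$.

The event $H(0,j')$ says that $\dist(0,\widetilde\Sigma)\le C_0h_{j'}$. When it occurs, Lemma \ref{geom}(b) places $\widetilde\Sigma$ within distance $Ch_{j'}$ of a $k$-dimensional subspace $T$ that depends only on $\widetilde\Sigma$. The event $H(z',j')$ says that $\dist(Oz',\widetilde\Sigma)\le C_0h_{j'}$, and so it forces $\dist(Oz'/|z'|,T)\le C\beta$. By Lemma \ref{sphere}, this has probability at most $C(1+s)^{-m/2}$ given $\widetilde\Sigma$.

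Finally, $s$ is binomial with parameters $\Delta=j'-j$ and $p_0$. Splitting according to whether $s\ge p_0\Delta/2$,
\[
\pr\big(H(0,j')\cap H(z',j')\mid\cF_j\big)\le C(1+\Delta)^{-m/2}\,\pr\big(H(0,j')\mid\cF_j\big)+e^{-p_0\Delta/8}.
\]
Since $(h_{j'}/h_j)^m\ge e^{-p_0\Delta/16}$, the estimate \eqref{two} follows from \eqref{one}.
\end{proof}

\end{document}
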